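\documentclass{amsart}
\usepackage{amssymb,amsmath,mathrsfs,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{conjecture}{Conjecture}
\newtheorem*{unthm}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\bB}{\mathbf{B}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bGa}{\boldsymbol{\Gamma}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\sF}{\mathscr{F}}
\newcommand{\sL}{\mathscr{L}}
\newcommand{\sE}{\mathscr{E}}
\newcommand{\RG}{R\Gamma}
\newcommand{\ltimesL}{\otimes^{\mathbb{L}}}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Tr}{Tr}
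\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}

\title[Sources for finite reductive groups]{Sources for finite reductive groups and the conjectures of Feit and Puig}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a finite reductive group and $p$ a prime other than its defining characteristic. We bound the dimension of a source of a simple module, or of a source algebra of a $p$-block, in terms of the rank of $G$ and the order of the vertex or defect group. The bound does not depend on the field over which $G$ is defined. We deduce the finiteness conjectures of Feit and Puig for groups of Lie type of bounded rank, and for the general linear groups of all ranks. Finally, we show for every odd prime that the vertex of a simple module does not bound the defect group of its block, which answers a question of Puig in the negative.
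\end{abstract}

\maketitle

\section{Introduction}

Denote by $k$ an algebraic closure of $\mathbb{F}_p$, and let $G$ be a finite group. Green attached two invariants to an indecomposable $kG$-module $M$. Its \emph{vertex} is a minimal subgroup $Q$ such that $M$ is a summand of a module induced from $Q$, and its \emph{source} is an indecomposable $kQ$-module from which it can be so obtained. If a block $B$ is viewed as a bimodule, its vertex is given by a defect group $P$. The part of the source is then played by the \emph{source algebra} $ikGi$, where $i$ is a primitive idempotent of $B^P$ with $\Br_P(i)\neq0$, taken together with the map $u\mapsto ui$ from $P$. The source algebra determines $B$ up to Morita equivalence, along with the vertices and sources of all its modules.

Dipper and Du~\cite{dipperdu} studied vertices for Iwahori--Hecke algebras of type $A$, which govern much of the representation theory of $\GL_n(q)$ in non-defining characteristic. Whitley~\cite{whitley} found the vertices of the blocks of these algebras as bimodules, and so proved the Dipper--Du conjecture. For the groups $\GL_n(q)$ themselves, the vertices of blocks are known from~\cite{fs}. This paper concerns the other invariant, the source, for these groups and for all finite reductive groups. There are two central conjectures, see~\cite{feit} and~\cite[\S38]{thevenaz}.

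\begin{conjecture}[Feit]
Given a finite $p$-group $Q$, only finitely many $kQ$-modules, up to isomorphism, are sources of simple modules of finite groups with vertex $Q$.
\end{conjecture}

\begin{conjecture}[Puig]
Given a finite $p$-group $P$, only finitely many interior $P$-algebras, up to isomorphism, are source algebras of blocks of finite groups with defect group $P$.
\end{conjecture}

Puig's conjecture is known for cyclic defect groups (see~\cite{linckelmann}), for Klein four defect groups~\cite{cekl}, and for symmetric groups~\cite{puigscopes}. Kessar~\cite{kessar} treated general linear groups over a fixed field. Danz and M\"uller~\cite{dm} proved Feit's conjecture for symmetric groups and several related families. Donovan's conjecture, which is the weaker form of Puig's conjecture for Morita equivalence, has recently been announced in~\cite{openai}. A Morita equivalence need not preserve sources, and we do not use that work.

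For groups of Lie type the difficulty is to let the field vary. Our main result gives a bound which is uniform in the field, and which does not depend on the size of the defect group.

\begin{unthm}[Boundedness of sources]
Let $\bG$ be a connected reductive group of dimension at most $n$, defined over a finite field of characteristic different from $p$, and let $G=\bG^F$. Let $Q$ be a $p$-subgroup of $G$, and $j$ a primitive idempotent of $(kG)^Q$ with $\Br_Q(j)\neq0$. Then for all simple $kG$-modules $S$,
\[\dim Sj\leq c(n,|Q|),\]
where $c$ depends only on $n$ and $|Q|$.
\end{unthm}

There is no restriction on the type of $\bG$ or on the block, and $p$ may be a bad prime. Combining this with the Jordan decomposition of blocks, we obtain the following.

\begin{unthm}[The conjectures of Feit and Puig]
Both conjectures hold for each of the following families of groups:
\begin{enumerate}[(a)]
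\item finite reductive groups of bounded rank, with $p$ not the defining characteristic;
\item quasi-simple groups of Lie type of bounded rank, in any characteristic, and in particular all exceptional groups;
\item the groups $\GL_m(q)$, for all $m$ and all $q$ prime to $p$;
\item if $p=2$, the groups $\mathrm{GU}_m(q)$, $\mathrm{Sp}_{2m}(q)$ and $\mathrm{SO}^{\pm}_m(q)$, for all $m$ and all odd $q$.
\end{enumerate}
\end{unthm}

We do not prove the conjectures for all finite groups. In particular, unitary, symplectic and orthogonal groups of unbounded rank are not covered when $p$ is odd.

Feit's conjecture would follow from Puig's if the vertex of a simple module bounded the order of the defect group of its block. This is false for $p=2$, by work of Erdmann~\cite{erdmanndihedral} on $\mathrm{PSL}_2(q)$. Puig asked whether it holds for odd $p$, see~\cite{zhang,dm}. We show that it does not, so the uniformity in our bound is really needed.

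\begin{unthm}[Puig's question]
Let $p$ be odd, and let $p^a$, with $a\geq1$, be the largest power of $p$ dividing $q-1$. Then the principal block of $\PGL_p(q)$, whose defect groups have order $p^{a(p-1)+1}$, has a simple module with vertex $C_p\times C_p$.
\end{unthm}

Our method builds on the work of Bonnaf\'e and Rouquier~\cite{br,brcomp} on Deligne--Lusztig complexes. Bonnaf\'e, Dat and Rouquier~\cite{bdr} studied the Brauer quotients of these complexes, and showed that they generate the derived category when all elementary abelian $p$-subgroups lie in tori. Our first estimate, Proposition~\ref{bounded}, is close in spirit to Eteve's tilting representations~\cite{eteve}, and we do not claim the resulting bound on decomposition numbers as new. The main new step is to combine it with a quantitative form of Borel's localisation theorem, applied to a subgroup of $\bG$ chosen so that non-toral elementary abelian subgroups need no separate treatment.

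Section 2 fixes notation. In Section 3 we bound the cohomology of certain local systems on $\bG$. Section 4 uses this to control restriction to elementary abelian subgroups, and Section 5 proves the bound on sources. In Section 6 we examine the effect of Jordan decomposition on sources. The two conjectures are treated in Section 7, and Puig's question in Section 8.

\section{Preliminaries}

Modules are finite-dimensional. Simple modules are right modules, and cohomology of varieties is \'etale cohomology.

\subsection{Local idempotents}

We refer to~\cite{thevenaz} for the following. Let a $p$-group $Q$ act on a finite group $\Gamma$. The Brauer homomorphism
\[\Br_Q:(k\Gamma)^Q\to kC_\Gamma(Q)\]
is surjective, and its kernel is the sum of the images of the relative traces $\Tr_R^Q$ for $R<Q$. A primitive idempotent of $(k\Gamma)^Q$ is \emph{local} if it is not in this kernel. Otherwise it lies in the image of $\Tr_R^Q$ for a single $R<Q$.

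Conjugacy classes of local primitive idempotents correspond to simple $kC_\Gamma(Q)$-modules. The class corresponding to $V$ occurs $\dim V\Br_Q(j)$ times in a primitive decomposition of an idempotent $j\in(k\Gamma)^Q$. Finally, for $R\leq Q$ and $x\in(k\Gamma)^R$,
\begin{equation}\label{brtr}
\Br_R(\Tr_R^Q(x))=\Tr_1^{N_Q(R)/R}(\Br_R(x)).
\end{equation}

\subsection{Reductive groups and local systems}

Let $\bG$ be a connected reductive group over an algebraic closure of a finite field of characteristic different from $p$. Let $F$ be an endomorphism such that some power $F^\delta$ is the Frobenius endomorphism of an $\mathbb{F}_{q^\delta}$-structure. This allows the Suzuki and Ree groups. Put $G=\bG^F$. For the general theory, see~\cite{ce,dl}.

Throughout, $\dim\bG\leq n$. A quantity is \emph{bounded} if it is at most some function of $n$ and of the order of any $p$-group named in the statement. As $|G|\leq(q+1)^n$, the bounds we seek in Sections 3--5 are trivial if $q\leq4^n$. In those sections we therefore assume that $q>4^n$.

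The Lang map $\sL:\bG\to\bG$, $g\mapsto g^{-1}F(g)$, is a $G$-torsor for left multiplication. So a $kG$-module $S$ defines a local system $\sF_S$ on $\bG$. For a locally closed subvariety $Z\subseteq\bG$ we have
\[\RG_c(Z,\sF_S)\cong S\ltimesL_{kG}\RG_c(\sL^{-1}(Z),k),\]
and we put
\[h(Z,S)=\sum_i\dim H^i_c(Z,\sF_S).\]
Right multiplication on the torsor makes $\sF_S$ equivariant for \emph{$F$-conjugation}, $x\mapsto g^{-1}xF(g)$. In particular $h(Z,S)$ is unchanged if $Z$ is replaced by an $F$-conjugate.

\section{Deligne--Lusztig complexes}

In this section we bound $h(Z,S)$ for simple $S$ and for certain subgroups $Z$ of $\bG$.

\subsection{The varieties}

Fix an $F$-stable Borel subgroup $\bB_0=\bT_0\bU_0$ with $\bT_0$ an $F$-stable maximal torus, and let $W$ be the Weyl group. For a sequence $\bw=(s_1,\dots,s_m)$ of simple reflections with $m\leq n$, put
\[Y(\bw)=\{(g_1\bU_0,\dots,g_m\bU_0):g_i^{-1}g_{i+1}\in\bU_0\dot s_i\bU_0\text{ for }1\leq i\leq m\},\]
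where $g_{m+1}=F(g_1)$. For the empty sequence put $Y(\emptyset)=G/\bU_0^F$. For each $w\in W$ we fix a reduced expression, and use it wherever a sequence is required.

We need the following facts. Isomorphisms of varieties are meant up to purely inseparable morphisms, which do not affect cohomology.
\begin{enumerate}[(i)]
\item $G$ acts on $Y(\bw)$ with stabilisers of order prime to $p$. The group $T_\bw$ of rational points of a maximal torus acts freely on the right. The quotient $X(\bw)$ is smooth of dimension $m$, and consists of tuples of Borel subgroups $(B_1,\dots,B_m)$ with $(B_i,B_{i+1})$ in relative position $s_i$, where $B_{m+1}=F(B_1)$. Allowing $B_i=B_{i+1}$ gives a smooth projective variety $\overline X(\bw)$. Its boundary is a normal crossings divisor $D_1\cup\dots\cup D_m$, whose strata are the $X(\bv)$ for proper subsequences $\bv$ of $\bw$. See~\cite[\S9]{dl} and~\cite{br}.
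\item The covering $Y(\bw)\to X(\bw)$ is tamely ramified along the boundary. If $I\leq T_\bw$ is the inertia group along $X(\bv)$, then $Y(\bw)/I$ extends to an \'etale covering across $X(\bv)$. Its restriction to $X(\bv)$ is $G$-equivariantly isomorphic to $Y(\bv)/I_\bv$ for a subgroup $I_\bv\leq T_\bv$. See~\cite[\S7]{br} and~\cite[Theorem 1.2]{brcomp}.
\item $Y(\bw)$ is a Deligne--Lusztig variety for $\bG^m$, with an endomorphism whose fixed points are $G$. So its Euler characteristic is a sum $\sum_\theta R_\bT(\theta)$ over the characters $\theta$ of $T_\bw$. By the orthogonality and disjointness theorems~\cite[\S6]{dl}, each irreducible character of $G$ has bounded multiplicity, in absolute value, in this sum.
\item Let $\bU$ be the unipotent radical of a Borel subgroup containing an $F$-stable maximal torus. Then $\sL^{-1}(\bU)$ is a $G$-equivariant fibration in affine spaces over $Y(w)$ for some $w\in W$. Every $w$ arises in this way.
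\end{enumerate}

The next lemma is the argument of~\cite[9.6, 9.7]{dl}, adapted to sequences which need not be reduced.

\begin{lemma}\label{affine}
The variety $Y(\bw)$ is affine.
\end{lemma}
\begin{proof}
Give the real span of the roots a scalar product invariant under $W$ and $q^{-1}F$. Let $\lambda$ be the dominant vector at distance $1$ from each wall of the dominant chamber. Then $F\lambda=q\lambda$, and $|\lambda-s\lambda|=2$ for each simple reflection $s$. Put $\mu_i=4^{m-i}\lambda$. The vectors
\[\nu_1=F\mu_m-s_1\mu_1,\qquad\nu_i=\mu_{i-1}-s_i\mu_i\quad(2\leq i\leq m)\]
are strictly dominant, as $q>4^n$. After a small perturbation and rescaling, we may assume that the $\mu_i$ are strictly dominant characters of $\bT_0$ with the same property.

Write $\mathcal{O}(\mu)$ for the line bundle on the flag variety which is ample when $\mu$ is strictly dominant. On $\overline X(\bw)$, the pullback of $\mathcal{O}(-s_i\mu_i)\boxtimes\mathcal{O}(\mu_i)$ by $(B_i,B_{i+1})$ has divisor $\langle\mu_i,\alpha_i^\vee\rangle D_i$, where $\alpha_i$ is the root of $s_i$. The product of these bundles is the ample bundle $\mathcal{O}(\nu_1)\boxtimes\dots\boxtimes\mathcal{O}(\nu_m)$. So the boundary is the support of an ample effective divisor. Hence $X(\bw)$ is affine, and so is its finite cover $Y(\bw)$.
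\end{proof}

\subsection{Bounding the complexes}

By (i), $\RG_c(Y(\bw),k)$ is a perfect complex of left $kG$-modules. Let $\Delta(\bw)$ be the minimal complex of projective modules representing it, and let $\Pi(\bw)$ be the direct sum of its terms. By Lemma~\ref{affine}, Artin vanishing and the self-injectivity of $kG$, the terms of $\Delta(\bw)$ lie in degrees $m,\dots,2m$. For a simple module $S$ put
\[b_i(\bw,S)=\dim H^i(S\otimes_{kG}\Delta(\bw)),\qquad b(\bw,S)=\sum_ib_i(\bw,S).\]
These are the multiplicities, in $\Delta(\bw)^i$ and in $\Pi(\bw)$, of the indecomposable projective module $P_S$ with $S\otimes_{kG}P_S\neq0$.

\begin{lemma}\label{boundary}
There is a bounded constant $c$ such that, for all simple $S$ and all $i>m$,
\[b_i(\bw,S)\leq c\sum_\bv b(\bv,S),\]
where $\bv$ runs over the proper subsequences of $\bw$.
\end{lemma}
\begin{proof}
Let $K$ be the cone of $\RG_c(Y(\bw),k)\to\RG(Y(\bw),k)$. By Lemma~\ref{affine}, the second complex has no cohomology above degree $m$, and the same then holds after applying $S\ltimesL_{kG}-$. So for $i>m$,
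\[b_i(\bw,S)\leq\dim H^{i-1}(S\ltimesL_{kG}K).\]

Let $\pi:Y(\bw)\to X(\bw)$ be the quotient map and $\iota:X(\bw)\to\overline X(\bw)$ the inclusion. Then $K$ is the cohomology of the boundary with coefficients in $R\iota_*\pi_*k$. Consider a stratum $X(\bv)$ of codimension $r$. The tame inertia group along it is $\widehat{\mathbb{Z}}'(1)^r$, and any open subgroup of this has cohomology $\bigwedge^*(k^r)$. So by (ii), the restriction of $R^t\iota_*\pi_*k$ to $X(\bv)$ is a sum of $\binom rt$ copies of the direct image of $k$ from $Y(\bv)/I_\bv$. Hence $K$ is an iterated extension of at most $3^m$ complexes of the form
\[\RG_c(Y(\bv)/I_\bv,k)[-t]\cong\big(\RG_c(Y(\bv),k)\ltimesL_{kI_\bv}k\big)[-t],\qquad0\leq t\leq m.\]

The group $I_\bv$ is abelian on at most $n$ generators. Whatever its order, $k$ therefore has a free $kI_\bv$-resolution of rank at most $\binom{u+n}{n}$ in degree $u$. Only $u\leq2m$ can contribute to degree $i-1$. So each of the above complexes contributes at most a bounded multiple of $b(\bv,S)$.
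\end{proof}

\begin{proposition}\label{bounded}
Each irreducible character of $G$ has bounded multiplicity in the lift of $\Pi(\bw)$ to characteristic zero. In particular, $b(\bw,S)$ is bounded.
\end{proposition}
\begin{proof}
We use induction on $m$. By Lemma~\ref{boundary}, $\bigoplus_{i>m}\Delta(\bw)^i$ is a summand of a bounded number of copies of $\bigoplus_\bv\Pi(\bv)$. So the claim holds for every term of $\Delta(\bw)$ except possibly $\Delta(\bw)^m$. The alternating sum of the characters of all the terms is the Euler characteristic in (iii). Hence the claim holds for $\Delta(\bw)^m$ as well.
\end{proof}

We say that a complex is \emph{built in boundedly many steps} from given complexes if it can be obtained from them by a bounded number of operations, each of which is a shift by $\pm1$, a cone, or passage to a direct summand. The following is a quantitative form of the generation theorem of~\cite{br}.

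\begin{proposition}\label{generation}
The module $\Pi=\bigoplus_{w\in W}\Pi(w)$ is built in boundedly many steps from the complexes $\Delta(w)$, $w\in W$. Every indecomposable projective module is a summand of $\Pi$. In particular, the decomposition numbers of $G$ are bounded.
\end{proposition}
\begin{proof}
Suppose that $b(v,S)=0$ for all $v\in W$ with $\ell(v)<m$. We claim that $b(\bv,S)=0$ for every sequence $\bv=(s_1,\dots,s_r)$ with $r<m$. This is clear for $r=0$. Otherwise, let $\mu:\prod_i\bU_0\dot s_i\bU_0\to\bG$ be multiplication. The pullback of the Lang torsor along $\mu$ is a fibration in affine spaces over $Y(\bv)$, so
\[b(\bv,S)=\dim H^*_c(\bG,\sF_S\otimes R\mu_!k).\]
In particular $b(v,S)=h(\bU_0\dot v\bU_0,S)$ for $v\in W$.

The complex $R\mu_!k$ is supported on the cells $\bB_0v\bB_0$ with $\ell(v)\leq r$. Such a cell maps to $\bT_0$ with fibres $\bU_0\dot vt\bU_0$, and each fibre is $F$-conjugate to $\bU_0\dot v\bU_0$. The cohomology sheaves of $R\mu_!k$ are constant on these fibres, by $\bU_0\times\bU_0$-equivariance. As $\sF_S$ has no compactly supported cohomology on any fibre, the claim follows.

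Now let $w\in W$ and $i>\ell(w)$. By the claim and Lemma~\ref{boundary}, each indecomposable summand of $\Delta(w)^i$ occurs in $\Pi(v)$ for some $v$ with $\ell(v)<\ell(w)$. Its multiplicity in $\Delta(w)^i$ is bounded, by Proposition~\ref{bounded}. So by induction on length, $\Delta(w)^i$ is built in boundedly many steps. The remaining term $\Delta(w)^{\ell(w)}$ is built from these terms and $\Delta(w)$.

The regular character of $G$ is a rational linear combination of the Euler characteristics of the $Y(w)$, by~\cite[\S7]{dl}. So each $P_S$ occurs in some $\Pi(w)$. The last statement now follows from Proposition~\ref{bounded}.
\end{proof}

\begin{proposition}\label{parabolic}
Let $\bL\bU$ be a Levi decomposition of a parabolic subgroup of $\bG$, with $\bL$ stable under $F$. Put $\bH=[\bL,\bL]\bU$. Then $h(\bH,S)$ is bounded for simple $kG$-modules $S$.
\end{proposition}
\begin{proof}
Let $\bT_L\bU_L$ be an $F$-stable Borel subgroup of $[\bL,\bL]$, with $\bT_L$ an $F$-stable maximal torus. The Bruhat decomposition splits $\bH$ into boundedly many cells $\bU_wZ_w$, where $Z_w=\dot w\bT_L\bU_L\bU$ and $\bU_w$ is the usual subgroup of $\bU_L$. The map $(u,z)\mapsto uzF(u)^{-1}$ is an isomorphism from $\bU_w\times Z_w$ to the cell. By equivariance, the pullback of $\sF_S$ comes from the factor $Z_w$. So it is enough to bound $h(Z_w,S)$.

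Choose $l\in[\bL,\bL]$ with $l^{-1}\dot wF(l)=1$. Then $F$-conjugation by $l$ takes $Z_w$ to $\bT_1\bU_1$, where
\[\bT_1=F(l)^{-1}\bT_LF(l),\qquad\bU_1=F(l)^{-1}\bU_L\bU F(l).\]
The torus $\bT_1$ is $F$-stable, and $\bU_1$ is the unipotent radical of a Borel subgroup of $\bG$ containing the $F$-stable maximal torus $\bT_1Z(\bL)^\circ$. So $h(\bU_1,S)$ is bounded, by (iv) and Proposition~\ref{bounded}.

The projection $\bT_1\bU_1\to\bT_1$ commutes with $F$-conjugation by $\bT_1$, which is transitive on $\bT_1$ with stabiliser $\bT_1^F$. Hence the compactly supported direct images of $\sF_S$ are the local systems attached to the $k\bT_1^F$-modules $H^i_c(\bU_1,\sF_S)$. Their composition factors are tame local systems of rank one on a torus, and each of these has total compactly supported cohomology of dimension at most $2^n$. Thus $h(Z_w,S)\leq2^nh(\bU_1,S)$.
\end{proof}

\section{Restriction to elementary abelian subgroups}

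\subsection{Small families}

Let $Q$ be a non-trivial $p$-group. For each maximal subgroup of $Q$, choose a homomorphism $\chi:Q\to\mathbb{F}_p$ with that kernel. Let $\zeta_Q\in H^*(Q,k)$ be the product of the Bocksteins $\beta(\chi)$. This class restricts to zero on every proper subgroup.

\begin{definition}
A family of objects of $D^b(kQ)$ is \emph{small} if there is an $m\geq0$ such that, for each $i$, multiplication by $\zeta_Q^m$ on $H^i(Q,K)$ has rank bounded independently of the member $K$ of the family.
\end{definition}

A family of complexes whose cohomology has bounded total dimension and lies in a fixed range of degrees is small. So is any family of modules induced from proper subgroups, regardless of their dimensions.

\begin{lemma}\label{thick}
Complexes built in boundedly many steps from the members of a small family form a small family.
\end{lemma}
\begin{proof}
Only cones need comment. Let $K'\to K\to K''$ be an exact triangle, and write $\zeta=\zeta_Q$. Suppose that $\zeta^m$ has rank at most $r''$ on $H^i(Q,K'')$, and at most $r'$ on $H^{i+m|\zeta|}(Q,K')$. Then $H^i(Q,K)$ has a subspace of codimension at most $r''$ which $\zeta^m$ sends into the image of $H^{i+m|\zeta|}(Q,K')$. So $\zeta^{2m}$ has rank at most $r'+r''$ on $H^i(Q,K)$.
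\end{proof}

The \emph{non-projective part} of a module is what remains after removing a maximal projective summand.

\begin{lemma}\label{detect}
Suppose that a family of $kQ$-modules restricts to a small family on each non-trivial elementary abelian subgroup of $Q$. Then the non-projective parts of its members have uniformly bounded dimension.
\end{lemma}
\begin{proof}
By induction on $|Q|$, we may assume the conclusion for the restrictions to each proper subgroup $R$. So for each $i\geq1$, $\dim H^i(R,N)$ is bounded as $N$ runs over the family.

The family is small for $Q$. If $Q$ is elementary abelian, this is the hypothesis. Otherwise $\zeta_Q$ is nilpotent, by Serre's theorem on products of Bocksteins (see~\cite{bensonbook}).

If $\chi$ has kernel $R$, then $\beta(\chi)$ is represented by an exact sequence
\begin{equation}\label{gysin}
0\to k\to k[Q/R]\to k[Q/R]\to k\to0.
\end{equation}
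So the kernel of $\beta(\chi)$ on $H^i(Q,N)$ has dimension at most $\dim H^i(R,N)+\dim H^{i+1}(R,N)$. It follows that a fixed power of $\zeta_Q$ has both bounded kernel and bounded rank on $H^1(Q,N)$. Hence $\dim H^1(Q,N)$ is bounded.

This is the dimension of the socle of $\Omega^{-1}N$. The non-projective part of $N$ embeds in the projective cover of $\Omega^{-1}N$, so it has dimension at most $|Q|^2\dim H^1(Q,N)$.
\end{proof}

\subsection{Localisation}

For the induction in Section 5 we must allow disconnected groups. Until the end of that section, $\bGa$ is a linear algebraic group with at most $n$ components, whose identity component $\bG$ is reductive of dimension at most $n$. It has an endomorphism $F$ as before, and $\Gamma=\bGa^F$. An \emph{action} of a $p$-group on $\bGa$ means an action by automorphisms of algebraic groups which commute with $F$.

\begin{lemma}\label{components}
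If a $p$-group $R$ acts on $\bGa$, then $C_{\bGa}(R)$ has reductive identity component and boundedly many components.
\end{lemma}
\begin{proof}
By induction we may assume that $R=\langle\sigma\rangle$ has order $p$, and then that $\bGa=\bG$. By~\cite[\S\S7, 8]{steinberg}, $C_\bG(\sigma)^\circ$ is reductive, and $\sigma$ stabilises a Borel subgroup and a maximal torus $\bT$ inside it. By the Bruhat decomposition, $C_\bG(\sigma)$ has at most $|W|$ times as many components as $C_\bT(\sigma)$. For $t\in C_\bT(\sigma)$, the element $t^p=t\sigma(t)\cdots\sigma^{p-1}(t)$ lies in $C_\bT(\sigma)^\circ$. So $C_\bT(\sigma)$ has at most $p^n$ components.
\end{proof}

Let a non-trivial elementary abelian $p$-group $E$ act on $\bGa$. Put $\bC=C_\bG(E)^\circ$ and $C=\bC^F$. Choose an idempotent $f_E\in kC$ such that $kCf_E$ contains each indecomposable projective $kC$-module exactly once.

\begin{proposition}\label{local}
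Fix $n$ and $E$. Let $\bGa$, $F$ and the action vary, and let $S$ run over the $k[\Gamma\rtimes E]$-modules which are simple over $k\Gamma$. Then the $kE$-modules $Sf_E$ form a small family.
\end{proposition}
\begin{proof}
Extend $F$ to $\bGa\rtimes E$ by letting it fix $E$. The Lang map $(\Gamma\rtimes E)\bG\to\bG$ is a torsor for $\Gamma\rtimes E$, and right multiplication by $E$ covers the action of $E$ on $\bG$. This makes $\sF_S$ an $E$-equivariant local system on $\bG$. Note that $S$ has length at most $n$ as a $kG$-module.

Let $\bT'\bU'$ be a Borel subgroup of $\bC$, with $\bT'$ an $F$-stable maximal torus. Choose a cocharacter of $\bT'$ which is positive on the roots of $\bU'$, and which is orthogonal to no non-zero weight of $\bT'$ on the Lie algebra of $\bG$. It defines an $E$-stable parabolic subgroup $\bL\bU$ of $\bG$, where $\bL=C_\bG(\bT')$ is $F$-stable and $C_\bU(E)^\circ=\bU'$. Put $\bH=[\bL,\bL]\bU$. By Proposition~\ref{parabolic}, the complexes $\RG_c(\bH,\sF_S)$ form a small family in $D^b(kE)$.

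For $A<E$, let $\bH_A$ be the set of points of $\bH$ with stabiliser exactly $A$. Then $E/A$ acts freely on $\bH_A$. Choose a factor $\beta(\chi)$ of $\zeta_E$ with $\chi$ trivial on $A$. Its action on $H^*(E,\RG_c(\bH_A,\sF_S))$ is multiplication by a class pulled back from $H^2(\bH_A/E,k)$. The $(n+1)$-th power of that class vanishes, as $\dim\bH_A\leq n$. So these complexes form a small family. By Lemma~\ref{thick}, so do the complexes $\RG_c(C_\bH(E),\sF_S)$.

Now $C_\bL(E)^\circ=C_\bC(\bT')=\bT'$, which is central in $\bL$. Hence $E$ has only finitely many fixed points on $[\bL,\bL]$, and so $C_\bH(E)^\circ=\bU'$. Therefore $\RG_c(C_\bH(E),\sF_S)$ has the direct summand
\[\RG_c(\bU',\sF_S)\cong S\ltimesL_{kC}\RG_c(\sL^{-1}(\bU')\cap\bC,k).\]
Since $E$ centralises $\bC$, it acts on the right-hand side through $S$ alone.

By (iv), applied to $\bC$, we have shown that the complexes $S\otimes_{kC}\Delta(w)$ form a small family, where $w$ runs over the Weyl group of $\bC$. By Proposition~\ref{generation}, $kCf_E$ is built from the $\Delta(w)$ in boundedly many steps. As $S\otimes_{kC}kCf_E=Sf_E$, Lemma~\ref{thick} finishes the proof.
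\end{proof}

\section{Bounding sources}

Let a $p$-group $Q$ act on $\bGa$. For an idempotent $j\in(k\Gamma)^Q$ and a subgroup $R\leq Q$, define
\[m_R(j)=\max_V\dim V\Br_R(j),\]
where $V$ runs over the simple $kC_\Gamma(R)$-modules. Our aim is to bound $m_1(j)$.

\begin{proposition}\label{step}
Suppose that every element of $\Tr_1^Q(jk\Gamma j)$ is nilpotent, and that $m_R(j)\leq m$ whenever $1\neq R\leq Q$. Then $m_1(j)$ is at most a function of $n$, $|Q|$ and $m$.
\end{proposition}
\begin{proof}
Let $S$ be a simple $k\Gamma$-module, and let $Q_S$ be the stabiliser in $Q$ of its isomorphism class. As $Q_S$ is a $p$-group, $S$ extends to $\Gamma\rtimes Q_S$. Thus $Sj$ is a $kQ_S$-module.

We first show that $Sj$ has no non-zero projective summand. Otherwise there is a $\varphi\in\End_k(Sj)$ such that $\Tr_1^{Q_S}(\varphi)$ is a non-zero idempotent. Choose $x\in jk\Gamma j$ acting as $\varphi$ on $Sj$, and as zero on the simple modules not isomorphic to $S$. Then $\Tr_1^Q(x)$ acts on $Sj$ as $\Tr_1^{Q_S}(\varphi)$. So it is not nilpotent, a contradiction.

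Let $E\leq Q_S$ be non-trivial and elementary abelian. Write $j$ as a sum of orthogonal primitive idempotents $j'$ of $(k\Gamma)^E$. Then $Sj=\bigoplus Sj'$ as $kE$-modules, and conjugate idempotents give isomorphic summands. If $j'$ is not local, then $Sj'$ is projective relative to a proper subgroup of $E$, so $\zeta_E$ annihilates its cohomology.

Each class of local idempotents occurs at most $m$ times in $j$. It occurs at least once in $f_E$, since $f_E$ annihilates no non-zero $kC$-module. So the sum of the $Sj'$ with $j'$ local is a summand of $(Sf_E)^{\oplus m}$. By Proposition~\ref{local}, the modules $Sj$ therefore restrict to a small family on $E$. Lemma~\ref{detect} now bounds $\dim Sj$.
\end{proof}

\begin{theorem}[Boundedness of sources]\label{main}
Let a $p$-group $Q$ act on $\bGa$, and let $j$ be a local primitive idempotent of $(k\Gamma)^Q$. Then $\dim Sj$ is bounded in terms of $n$ and $|Q|$, for all simple $k\Gamma$-modules $S$.
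\end{theorem}
\begin{proof}
We bound $m_R(j)$ by downward induction on $R$. As $\Br_Q(j)$ is primitive, $m_Q(j)=1$.

Let $R<Q$, and put $N=N_Q(R)/R$ and $j'=\Br_R(j)$. Then $N$ acts on $C_{\bGa}(R)$ and fixes $j'$. The algebra $(jk\Gamma j)^Q$ is local, and its ideal $\Tr_R^Q((jk\Gamma j)^R)$ does not contain $j$. So this ideal is nilpotent. By (\ref{brtr}), its image under $\Br_R$ is $\Tr_1^N(j'kC_\Gamma(R)j')$, which is therefore nilpotent too.

For $R<R'\leq N_Q(R)$ we have $m_{R'/R}(j')=m_{R'}(j)$, and this is bounded by induction. By Lemma~\ref{components}, we may apply Proposition~\ref{step} to $N$ acting on $C_{\bGa}(R)$, with a larger but bounded value of $n$. This bounds $m_1(j')=m_R(j)$. The theorem is the case $R=1$.
\end{proof}

\begin{corollary}\label{dimension}
Let $G=\bG^F$, with $\bG$ connected reductive of dimension at most $n$.
\begin{enumerate}[(a)]
\item A source of a simple $kG$-module with vertex $Q$ has dimension bounded in terms of $n$ and $|Q|$.
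\item A source algebra of a block of $kG$ with defect group $P$ has dimension bounded in terms of $n$ and $|P|$.
\end{enumerate}
\end{corollary}
\begin{proof}
A source of $S$ is a summand of $Sj$ for some primitive idempotent $j\in(kG)^Q$. As the source has vertex $Q$, the idempotent $j$ is local. This gives (a).

For a source idempotent $i$ we have
\[\dim ikGi=\sum_{S,S'}c_{SS'}\dim(Si)\dim(S'i),\]
where $S$ and $S'$ run over the simple modules of the block, and the $c_{SS'}$ are its Cartan invariants. By the Brauer--Feit theorem, the block has at most $|P|^2$ irreducible characters. So the number of terms is bounded, and by Proposition~\ref{generation} so are the $c_{SS'}$. This gives (b).
\end{proof}

\section{Jordan decomposition}

To pass from bounded dimension to finiteness, we need to control fields of definition. From now on $\bG$ is connected and $q$ is arbitrary.

Let $\bG^*$ be the dual group, and let $s\in G^*=\bG^{*F}$ be a semisimple $p'$-element. Write $\sE_p(G,s)$ for the union of the rational Lusztig series $\sE(G,st)$, where $t$ runs over the $p$-elements of $C_{G^*}(s)$. By a theorem of Brou\'e and Michel this is a union of blocks, see~\cite[Chapter 9]{ce}. We denote its idempotent by $e_s^G$. A semisimple element is \emph{quasi-isolated} if its centraliser lies in no proper Levi subgroup of $\bG^*$.

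\subsection{Quasi-isolated blocks}

Put $\bZ=Z(\bG^*)^\circ$. Each $z\in\bZ^F$ gives a linear character $\hat z$ of $G$, and multiplication by $\hat z$ takes $\sE(G,x)$ to $\sE(G,xz)$. We have
\begin{equation}\label{isolated}
x^{|W|}\in\bZ\quad\text{if $x$ is quasi-isolated.}
\end{equation}
Indeed, let $x$ lie in a maximal torus $\bT^*$, and let $W_x$ be its stabiliser in the Weyl group. The torus $C_{\bT^*}(W_x)^\circ$ is centralised by $C_{\bG^*}(x)$, so it equals $\bZ$. It contains the image of the norm map $y\mapsto\prod_{w\in W_x}w(y)$, and hence contains $x^{|W_x|}$.

\begin{lemma}\label{count}
The number of simple $kGe_s^G$-modules is bounded in terms of $n$.
\end{lemma}
\begin{proof}
This number is the dimension of the span of the restrictions of $\sE_p(G,s)$ to $p$-regular elements. We use induction on $\dim\bG$. Up to conjugacy in $C_{G^*}(s)$, each element $st$ lies in one of a bounded number of $F$-stable maximal tori $\bT^*$ containing $s$. Fix one of these.

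If $st$ is not quasi-isolated, then its centraliser lies in a proper $F$-stable Levi subgroup $\bL^*\supseteq\bT^*$. There are boundedly many of these. Each character in $\sE(G,st)$ is then, up to sign, the Lusztig induction of a character in $\sE_p(\bL^F,s)$. Lusztig induction commutes with restriction to $p$-regular elements. So by induction these characters contribute a space of bounded dimension.

By (\ref{isolated}), the $p$-elements $t\in\bT^{*F}$ for which $st$ is quasi-isolated lie in at most $|W|^n$ cosets of the Sylow $p$-subgroup of $\bZ^F$. Elements of the same coset give the same restrictions, since a linear character of $p$-power order is trivial on $p$-regular elements. Finally, each series $\sE(G,st)$ has at most $|W|^2$ members.
\end{proof}

\begin{proposition}\label{qi}
Fix $n$. The conjectures of Feit and Puig hold for the simple modules and blocks of the algebras $kGe_s^G$, where $\dim\bG\leq n$ and $s$ is quasi-isolated.
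\end{proposition}
\begin{proof}
By (\ref{isolated}), there is a bounded $a\geq1$ with $s^{p^a}=sz$ for some $p'$-element $z\in\bZ^F$. The Frobenius map of $k$ takes $e_s^G$ to $e_{s^p}^G$. So, for the appropriate choice of sign, the ring automorphism
\[\phi:\sum_g\lambda_gg\mapsto\sum_g\lambda_g^{p^a}\hat z(g)^{\pm1}g\]
of $kG$ fixes $e_s^G$. It also fixes every $p$-element of $G$. By Lemma~\ref{count}, a bounded power of $\phi$ fixes each simple module and each block of $kGe_s^G$.

The sources of a simple module with given vertex $Q$ are conjugate under $N_G(Q)$, so they form at most $|\Aut(Q)|$ isomorphism classes. Hence each is isomorphic to its twist by $\lambda\mapsto\lambda^{p^b}$, for some bounded $b$. By Lang's theorem it is defined over $\mathbb{F}_{p^b}$.

Similarly, the source idempotents of a block with given defect group $P$ form at most $|\Aut(P)|$ conjugacy classes in $(kG)^P$. So a bounded power of $\phi$, followed by conjugation by a unit of $(kG)^P$, fixes a given source idempotent $i$. This gives a semilinear automorphism of $ikGi$ fixing $ui$ for all $u\in P$. Its fixed points are a form of the interior $P$-algebra $ikGi$ over a finite field of bounded degree.

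In both cases the dimension is bounded by Corollary~\ref{dimension}, so there are only finitely many possibilities.
\end{proof}

\subsection{The source of the Bonnaf\'e--Rouquier equivalence}

In this subsection we assume no bound on $\dim\bG$. Let $\bL^*$ be an $F$-stable Levi subgroup containing $C_{\bG^*}(s)$. Let $\bL\bU$ be a parabolic subgroup of $\bG$ with $\bL$ dual to $\bL^*$, put $L=\bL^F$, and let
\[Y=\{g\bU:g^{-1}F(g)\in\bU\cdot F(\bU)\}.\]
For a $p$-subgroup $Q\leq L$, put
\[d_Q=\dim C_\bU(Q)-\dim C_{\bU\cap F(\bU)}(Q).\]
Bonnaf\'e and Rouquier~\cite{br} proved that $M=H_c^{d_1}(Y,k)e_s^L$ induces a Morita equivalence between $kGe_s^G$ and $kLe_s^L$. We regard $M$ as a $k[G\times L]$-module.

By Rickard~\cite{rickard}, $\RG_c(Y,k)e_s^L$ is represented by a bounded complex $K$ of $p$-permutation modules, whose Brauer quotients are computed from the fixed points on $Y$. These are determined in~\cite[\S\S3, 4, 7]{bdr}. If a $p$-subgroup $R\leq G\times L$ is not conjugate to a diagonal subgroup $\Delta Q$ with $Q\leq L$, then $K(R)$ is acyclic. The complex $K(\Delta Q)$ is the analogous complex for $C_\bG(Q)$, and its cohomology is concentrated in degree $d_Q$.

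We also use the following fact, due to Bouc~\cite{bouc}. If all the Brauer quotients of a bounded complex of $p$-permutation modules have cohomology only in degree zero, then the complex is homotopy equivalent to a $p$-permutation module placed in degree zero. The next proof uses this in the manner of Rickard's endosplit $p$-permutation resolutions (see~\cite{linckelmann}).

\begin{proposition}\label{endo}
Each indecomposable summand of $M$ has a vertex $\Delta P$ with $P\leq L$, and a source $V$ such that $V\otimes V^*$ and $V\otimes V$ are permutation modules.
\end{proposition}
\begin{proof}
Brauer quotients of $p$-permutation modules commute with duals and tensor products. So all Brauer quotients of $K\otimes_kK^*$ have cohomology only in degree zero. Hence $M\otimes_kM^*$ is a $p$-permutation module, and its Brauer quotient at $R$ vanishes unless $R$ is conjugate to a diagonal subgroup. This proves the statements about the vertex and about $V\otimes V^*$.

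For $Q\leq P$, the integer $d_Q$ is the dimension of the $Q$-fixed points of the $P$-module $\mathrm{Lie}(\bU)/\mathrm{Lie}(\bU\cap F(\bU))$. This module is in characteristic different from $p$, so it lifts to a complex representation $X$ of $P$ with the same fixed point dimensions. Let $\Sigma$ be the reduced cochain complex of an equivariant triangulation of the sphere $X\cup\{\infty\}$. This is a complex of permutation $kP$-modules, and $\Sigma(Q)$ has cohomology $k$ concentrated in degree $2d_Q$. Applying Bouc's result to $K\otimes K\otimes\Sigma^*$ over $\Delta P$ shows that $M\otimes M$ is a permutation module for $\Delta P$. Hence so is its summand $V\otimes V$.
\end{proof}

For a $p$-group $P$, let $\mathscr{V}(P)$ be the set of isomorphism classes of indecomposable endopermutation $kP$-modules with vertex $P$ whose class in the Dade group has order at most two. The Dade group is finitely generated~\cite{puigdade}, so $\mathscr{V}(P)$ is finite.

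\begin{corollary}\label{transfer}
If either conjecture holds for the blocks of a family of algebras $kLe_s^L$, then it holds for the blocks of the corresponding algebras $kGe_s^G$.
\end{corollary}
\begin{proof}
We use Puig's description of Morita equivalences with endopermutation source, see~\cite[\S9.11]{linckelmann}. Corresponding blocks have a common defect group $P$, and have source algebras $A$ and $A'$ with
\[A\cong\varepsilon(\End_k(V)\otimes A')\varepsilon\]
as interior $P$-algebras, for some $P$-fixed idempotent $\varepsilon$. As a $kP$-module, each simple $A$-module is a summand of the tensor product of $V$ with the corresponding simple $A'$-module. The same holds with $A$ and $A'$ exchanged and $V$ replaced by $V^*$.

By Proposition~\ref{endo}, $V\in\mathscr{V}(P)$. For given $V$ and $A'$ there are finitely many conjugacy classes of idempotents $\varepsilon$. This proves the statement for Puig's conjecture.

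It also follows that corresponding simple modules have a common vertex $Q$, and have sources $N$ and $N'$ with $N$ a summand of $V_Q\otimes N'$. Here $V_Q\in\mathscr{V}(Q)$ is the indecomposable summand with vertex $Q$ of the restriction of $V$. This proves the statement for Feit's conjecture.
\end{proof}

\section{The conjectures of Feit and Puig}

\begin{theorem}\label{boundedrank}
Fix $n$. The conjectures of Feit and Puig hold for the groups $\bG^F$, where $\bG$ is connected reductive of dimension at most $n$, in characteristic different from $p$.
\end{theorem}
\begin{proof}
Each block belongs to $kGe_s^G$ for some $s$. Let $\bL^*$ be the centraliser of the torus $Z(C_{\bG^*}(s))^\circ$. This is the smallest Levi subgroup containing $C_{\bG^*}(s)$. It is $F$-stable, and $s$ is quasi-isolated in it. Now apply Proposition~\ref{qi} to $\bL$, and then Corollary~\ref{transfer}.
\end{proof}

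\begin{corollary}
Both conjectures hold for the quasi-simple groups of Lie type of bounded rank.
\end{corollary}
\begin{proof}
With finitely many exceptions, such a group is $\bG^F/Z$, where $\bG$ is simple and simply connected, and $Z$ is central of bounded order.

Suppose that $p$ is not the defining characteristic. Let $Z_p$ be the Sylow $p$-subgroup of $Z$. Inflating a simple module to $\bG^F$ extends its vertex by $Z_p$ and inflates its source. Likewise, each block of $\bG^F/Z$ is the image of a block of $\bG^F$, and its defect group and source algebra are obtained by factoring out $Z_p$. As $|Z_p|$ is bounded, Theorem~\ref{boundedrank} applies.

If $p$ is the defining characteristic, then every non-projective simple module has a Sylow $p$-subgroup as vertex~\cite{dipper}. So only finitely many of these groups have a given non-trivial vertex of a simple module, or a given non-trivial defect group.
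\end{proof}

To remove the bound on the rank, we use the following consequence of Kn\"orr's theorem.

\begin{lemma}\label{knorr}
Let $S$ be a simple module of a finite group, with vertex $Q$. Then the ranks of the elementary abelian subgroups of a defect group of its block are bounded in terms of $|Q|$.
\end{lemma}
\begin{proof}
By~\cite{knorr}, there is a defect group $P\geq Q$ with $C_P(Q)\leq Q$. Let $A$ be a maximal abelian normal subgroup of $P$, of rank $r$. The $\mathbb{F}_pQ$-module $\Omega_1(A)$ has fixed points of dimension at least $r/|Q|$, and these lie in $Q$. So $r$ is bounded. As $C_P(A)=A$, the group $P/A$ embeds in $\Aut(A)$, whose $p$-subgroups have rank bounded in terms of $r$.
\end{proof}

\begin{theorem}\label{gl}
Both conjectures hold for the groups $\GL_m(q)$, where $m$ is arbitrary and $q$ is any prime power prime to $p$. If $p=2$, they also hold for the groups $\mathrm{GU}_m(q)$, $\mathrm{Sp}_{2m}(q)$ and $\mathrm{SO}^\pm_m(q)$ with $m$ arbitrary and $q$ odd.
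\end{theorem}
\begin{proof}
In all these cases $C_{\bG^*}(s)$ is itself a Levi subgroup $\bL^*$, for every semisimple $p'$-element $s$. Twisting by a linear character of $p'$-order identifies $kLe_s^L$ with $kLe_1^L$, and does not alter sources or source algebras. By Corollary~\ref{transfer}, it is enough to treat the unipotent blocks of $L$.

If $G=\GL_m(q)$, then $L$ is a direct product of general linear groups over extensions of $\mathbb{F}_q$. In the other cases it is a direct product of groups of the kinds listed in the theorem. Vertices and defect groups are direct products over these factors, while sources and source algebras are tensor products. A factor in which the block has defect zero contributes nothing, and the number of other factors is bounded by the order of the vertex or defect group. So we may consider a unipotent block of a single factor. By Lemma~\ref{knorr}, we may assume for both conjectures that its defect groups have bounded rank.

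If $p=2$, the only unipotent block is the principal block~\cite[Theorem 21.14]{ce}. The rank of a Sylow $2$-subgroup tends to infinity with $m$, uniformly in $q$. So $m$ is bounded, and Theorem~\ref{boundedrank} applies.

Now let $p$ be odd, and let $e<p$ be the order of $q$ modulo $p$. By~\cite{fs}, a unipotent block of $\GL_m(q)$ is labelled by an $e$-core and a weight $w$, and its defect groups are Sylow $p$-subgroups of $\GL_{ew}(q)$. These have rank at least $w$, so $w$ is bounded. If $e=1$, then $m=w$, and we are done.

If $e>1$, we use the Scopes reduction of Jost~\cite{jost} and Kessar~\cite{kessar}. This gives a Morita equivalence with a unipotent block of $\GL_{m'}(q)$, where $m'$ is bounded in terms of $e$ and $w$ alone. It is a composite of equivalences given by summands of Harish-Chandra induction bimodules. These are $p$-permutation bimodules, so the two blocks have isomorphic source algebras. Theorem~\ref{boundedrank} applies once more.
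\end{proof}

\section{Puig's question}

We finish by showing that Feit's conjecture does not reduce to blocks of bounded defect, for any odd prime. The argument for relative projectivity follows the idea of Benson~\cite{benson} that a module with a sufficiently small variety is induced from a small subgroup.

\begin{theorem}\label{question}
Let $p$ be odd, and let $p^a$, with $a\geq1$, be the largest power of $p$ dividing $q-1$. Then the principal block of $G=\PGL_p(q)$ has a simple module $S$ with vertex $C_p\times C_p$. Its defect groups have order $p^{a(p-1)+1}$.
\end{theorem}
\begin{proof}
We first construct $S$. Let $\theta$ be a character of $\mathbb{F}_{q^p}^\times$ of order $p^{a+1}$. As $\theta^q\neq\theta$, it labels a cuspidal irreducible character of $\GL_p(q)$, of degree $\prod_{i=1}^{p-1}(q^i-1)$. This lies in the principal block, which is the only unipotent block~\cite{fs}.

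Let $H\leq\GL_p(q)$ be the subgroup of matrices with last row $(0,\dots,0,1)$. By Gelfand's theorem~\cite{gelfand}, a cuspidal character remains irreducible on $H$. Its degree has $p$-part $p^{a(p-1)}=|H|_p$, so the restriction has defect zero. Hence its reduction $S$ modulo $p$ is simple, and is projective over $kH$. As $\theta$ has $p$-power order, the scalars act trivially on $S$. So $S$ is a simple module in the principal block of $G$. It is not projective, since $|G|_p=p^{a(p-1)+1}$.

A Sylow $p$-subgroup of $G$ is $P=T\rtimes\langle\sigma\rangle$, where $T$ is the Sylow $p$-subgroup of the diagonal torus, and $\sigma$ is the matrix of a $p$-cycle. As $T$ lies in the image of $H$, the module $S$ is projective over $kT$.

The group $Z=C_T(\sigma)$ has order $p$. Each $x\in P\setminus T$ has order $p$, because the $p$-th power of a representing matrix is scalar. So $C_P(x)=\langle x\rangle\times Z\cong C_p\times C_p$. Let $\mathscr{X}$ be a set of representatives of the $P$-conjugacy classes of these centralisers. Every elementary abelian subgroup of $P$ lies in $T$ or in a conjugate of a member of $\mathscr{X}$. Each $E\in\mathscr{X}$ is a proper self-centralising subgroup of $P$, so $N_P(E)/E$ has order $p$, and acts on $E$ by the transvections fixing $Z$.

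Let $v\in H^2(P,k)$ be the Bockstein of a homomorphism $P\to\mathbb{F}_p$ with kernel $T$. For $E\in\mathscr{X}$, let $u_E\in H^2(E,k)$ be the Bockstein of a homomorphism which is non-trivial on $Z$. Put
\[y=v^{p-1}+\sum_{E\in\mathscr{X}}\Tr_E^P(u_E^{p-1}).\]
Transfers from proper subgroups to an elementary abelian group are zero. So by the Mackey formula, the restriction of $y$ to $E\in\mathscr{X}$ is
\[v^{p-1}+\sum_{c\in\mathbb{F}_p}(u_E+cv)^{p-1}=0.\]
In particular $y$ vanishes on $Z$. For the same reason, each term of $y$ vanishes on any elementary abelian subgroup of $T$ not contained in $Z$. By Quillen's theorem (see~\cite{bensonbook}), $y$ is nilpotent. Hence some power of $v$ is a sum of transfers from members of $\mathscr{X}$.

Tensor the sequence (\ref{gysin}) for $T<P$ with $S$. The two middle terms are then projective, so $v$ maps to a unit in the Tate cohomology ring $\widehat{\mathrm{Ext}}{}^*_{kP}(S,S)$. Therefore the identity of $S$ is a sum of relative traces from members of $\mathscr{X}$, modulo maps which factor through a projective module. Such maps are relative traces too. By Higman's criterion, $S$ has a vertex contained in some $E\in\mathscr{X}$.

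A simple module with a cyclic vertex lies in a block with that vertex as its defect group~\cite{erdmanncyclic}. So the vertex of $S$ is not cyclic, and must be $E$.
\end{proof}

By Dirichlet's theorem, every $a\geq1$ occurs. So for each odd prime $p$, simple modules with vertex $C_p\times C_p$ lie in blocks of arbitrarily large defect. By Theorem~\ref{boundedrank}, the modules of Theorem~\ref{question} nevertheless have only finitely many sources.

\end{document}
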